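\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\wt}{\widetilde}
\title{Subgroup distortion, height, and \\ hyperbolic free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine which finitely generated subgroups of a hyperbolic free-by-cyclic group are quasiconvex. A subgroup $H$ is distorted exactly when it contains an infinite finitely generated subgroup that is conjugated into itself by an element with no positive power in $H$. No assumption is made on the monodromy, so the hyperbolic hydra are included. It follows that finitely generated subgroups of finite height are quasiconvex. This answers Swarup's question for hyperbolic free-by-cyclic groups and for hyperbolic one-relator groups.

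\medskip\noindent\textbf{2020 Mathematics Subject Classification: 20F67, 20F65}
\end{abstract}

\section{Introduction}

A finitely generated subgroup of a hyperbolic group is quasiconvex exactly when it is undistorted. For closed hyperbolic 3-manifold groups, it is known how this can fail. By the Tameness Theorem \cite{Agol,CG} and Canary's Covering Theorem \cite{Canary}, a finitely generated subgroup is either quasiconvex or a virtual fibre.

One consequence can be stated in any group. A subgroup $H\le G$ has \emph{finite height} when there is an $n$ such that $\bigcap_{i=1}^n g_i^{-1}Hg_i$ is finite whenever the cosets $Hg_1,\dots,Hg_n$ are distinct. Gitik, Mitra, Rips \& Sageev showed that quasiconvex subgroups of hyperbolic groups have finite height \cite{GMRS}. Swarup asked whether the converse holds for finitely presented subgroups \cite[Question 1.8]{Bestvina}. It does for 3-manifold groups, by the dichotomy above, and Mitra proved it for vertex groups of certain splittings \cite{MitraHeight}.

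Free-by-cyclic groups are close relatives of fibred 3-manifold groups, and their finitely generated subgroups are finitely presented \cite{FH}. Following Scott \& Swarup \cite{SS}, quasiconvexity has been studied for subgroups \emph{of the fibre} by Mitra \cite{MitraSS}, Dowdall \& Taylor \cite{DT}, Mj \& Rafi \cite{MR}, and Ghosh \cite{Ghosh}. Linton characterized the hyperbolic mapping tori of free groups in which \emph{all} finitely generated subgroups are quasiconvex \cite{Linton}. He posed the problem of determining the quasiconvex subgroups in general, and recorded a conjectural answer for fully irreducible monodromy.

As Linton points out, the 3-manifold dichotomy is false for reducible monodromy. The hyperbolic hydra $\Gamma_k=F\rtimes\langle t\rangle$ of Brady, Dison \& Riley have free subgroups $\Lambda_k$ whose distortion is at least the $k$-th Ackermann function \cite{BDR}, whereas fibres are exponentially distorted. However, $\Lambda_k$ contains a finitely generated subgroup $\langle b_1,\dots,b_l\rangle$ normalized by $t$, and $\Lambda_k\cap\langle t\rangle=\{1\}$.

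In this article we show that this feature of the hydra is shared by every distorted subgroup. Call an infinite finitely generated subgroup $B\le H$ a \emph{semi-fibre of $H$} when there is an $s\in G$ with
\[ sBs^{-1}\le B \qquad\text{and}\qquad s^n\notin H \ \text{ for all } n\ge1. \]

\begin{thm}\label{main}
Suppose $G$ is hyperbolic and virtually free-by-cyclic, with free kernel of finite or infinite rank. For a finitely generated subgroup $H\le G$, the following are equivalent:
\begin{enumerate}
\item[(a)] $H$ is quasiconvex;
\item[(b)] $H$ has finite height;
\item[(c)] $H$ has no semi-fibre.
\end{enumerate}
\end{thm}

The implication (a)$\Rightarrow$(b) is \cite{GMRS}. For (b)$\Rightarrow$(c), note that a semi-fibre lies in $s^{-n}Hs^n$ for all $n\ge0$ and the cosets $Hs^n$ are distinct. Our task is (c)$\Rightarrow$(a).

Hyperbolic one-relator groups are virtually free-by-cyclic, by the recent preprint \cite{OpenAI} together with work of Kielak \& Linton \cite{KL}. So we get:

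\begin{cor}
In a hyperbolic one-relator group, every finitely generated subgroup of finite height is quasiconvex. In particular, so is every finitely generated malnormal subgroup.
\end{cor}

The proof bears some resemblance to the method of \emph{shadows} that Baker \& Riley used to construct Cannon--Thurston maps for hyperbolic hydra \cite{BR}. They push a path in $\Lambda_k$ along the flow into the Cayley tree of the fibre. Mitra's work on the fibre then turns information about this shadow into information about geodesics in $\Gamma_k$. The remaining pieces are controlled because a vertical line meets $\Lambda_k$ at most once.

A general $H$ has no basis whose shadows can be followed letter by letter. We instead push its whole Cayley graph along the flow for infinite time, and obtain a shadow in an $\mathbb R$-tree. The role of the vertical lines is played by arcs in this shadow that are disjoint from all their $H$-translates. We show that, in the absence of semi-fibres, such arcs account for everything that happens far from $H$.

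Other ingredients are familiar. The Euler characteristic estimate in Section~\ref{shadows} is in the spirit of Feighn \& Handel \cite{FH} and of Wise's nonpositive immersions \cite{Wise}. The count of boundary arrows in Section~\ref{cuts} resembles McCammond \& Wise's perimeter \cite{MW}, and that section also uses Dunwoody's tracks \cite{Dunwoody}.

\emph{The organization of this article.} Section~\ref{trees} contains background. Section~\ref{induction} shows that $H$ meets smaller mapping tori in finitely generated subgroups, and sets up an induction. Section~\ref{cuts} extracts semi-fibres from large sets with small boundary. Section~\ref{shadows} analyses the shadow of $H$, and Section~\ref{geodesics} completes the proof of Theorem~\ref{main}.

\section{Free-by-cyclic groups and their trees}\label{trees}

Until the end of Section~\ref{geodesics}, $G=F\rtimes\Z$ is hyperbolic, $F$ is free of finite rank $m$, and $\pi:G\to\Z$ is the projection. Two things are \emph{near} when the distance between them is bounded in terms of $G$, $H$, and constants already fixed.

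Represent the monodromy by a relative train track map $f:\Gamma\to\Gamma$ \cite[Theorem 5.12]{BH}, and let $X$ be the universal cover of its mapping torus. For each $n\in\Z$, the complex $X$ contains a copy $X_n$ of the tree $\wt\Gamma$, called \emph{level $n$}, and $gX_n=X_{n+\pi(g)}$. The equivariant \emph{flow} $f:X_n\to X_{n+1}$ is a quasi-isometry. Each vertex $v$ is joined to $f(v)$ by a \emph{vertical} edge. Each edge $e$ in a level is the bottom of exactly one 2-cell, the cell \emph{above} $e$, whose top is $f(e)$.

The levels are uniformly properly embedded in $X$. A \emph{section} is a sequence of points, one in each of an interval of levels, with consecutive points near each other. Sections are uniform quasigeodesics.

\begin{lemma}[Mitra \cite{MitraTrees}]\label{ladder}
Suppose $Y_n\subseteq X_n$ are subtrees and each $f(Y_n)$ is at Hausdorff distance at most $C$ from $Y_{n+1}$. Then $\bigcup Y_n$ is quasiconvex. For $z\in X_n$, the points of $Y_{n+k}$ closest to $f^k(z)$, for $k\geq0$, form a section. The constants depend only on $C$.
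\end{lemma}

Indeed, closest-point projections in trees commute with quasi-isometries up to bounded error. So projecting within each level is a coarsely Lipschitz retraction onto $\bigcup Y_n$.

A \emph{mapping torus in $G$} is a subgroup $P$ with $P\cap F$ finitely generated and $\pi(P)\ne0$. It is quasiconvex: either it is cyclic, or Lemma~\ref{ladder} applies to the minimal subtrees of $P\cap F$.

Call the edges of $X$ over the highest stratum of $\Gamma$ \emph{top edges}. Call all others, including vertical edges, \emph{lower}. The transition matrix of the highest stratum is irreducible; let $\lambda\ge1$ be its Perron--Frobenius eigenvalue. The construction of \cite[Part II]{GJLL} gives an $\mathbb R$-tree $T$, on which $g\in G$ scales distances by $\lambda^{-\pi(g)}$, and an equivariant map $\theta$ from $X$ onto $T$. This map is constant along flow lines and on lower edges. We use the following facts from \cite{GJLL,GL}.

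\begin{enumerate}
\item[(T1)] $F$ has trivial arc stabilizers, and its point stabilizers have rank less than $m$. It has finitely many orbits of branch points, and of directions at branch points.
\item[(T2)] If $\lambda=1$, then $T$ is simplicial and $\theta$ maps top edges onto edges.
\item[(T3)] A top edge $e$ in level $n$ maps monotonically onto a segment $\theta(e)$ of length $\lambda^{-n}|e|$, where $|e|>0$ depends only on the image of $e$ in $\Gamma$. No top edges cancel when $f^k(e)$ is tightened, and their images subdivide $\theta(e)$ in order.
\item[(T4)] There is a $C_0$ such that if $z$ lies on the segment $[a,b]\subseteq X_n$, then $\theta z$ is within $C_0\lambda^{-n}$ of $[\theta a,\theta b]$.
\end{enumerate}
The top edges of $f(e)$ are the \emph{children} of $e$. Those of $f^k(e)$, for $k\ge0$, are its \emph{descendants}.

Let $\cX\subseteq T$ consist of the branch points and the images of vertices of $X$. The vertex images from each level contain those from the level below, and they form boundedly many $F$-orbits. So $\cX$ consists of finitely many $F$-orbits. Hence, for $x\in\cX$, the stabilizer $G_x$ is a mapping torus with $\rk(G_x\cap F)<m$. Likewise, each direction at $x$ is fixed by some $g$ with $\pi(g)>0$.

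Choose a set $\cV$ of points in the levels which consists of finitely many $G$-orbits, contains all vertices, and has $\theta(\cV)=\cX$. Put $N_x=\cV\cap\theta^{-1}(x)$. Then $G_x$ acts cofinitely on $N_x$, so the sets $N_x$ are uniformly quasiconvex.

Two segments \emph{overlap} when they share more than a point. Let $c_0=\frac12\min|e|$. When $\lambda>1$, the \emph{scale} of a segment $J$ is the integer $n$ with $c_0\lambda^{-n-1}<|J|\le c_0\lambda^{-n}$.

\begin{lemma}\label{overlap}
Suppose $\lambda>1$.
\begin{enumerate}
\item[(1)] For top edges $e$ and $e'$, every nondegenerate subsegment of $\theta(e)\cap\theta(e')$ contains the image of a common descendant.
\item[(2)] Given $c>0$, there is a bound on the number of top edges in level $n$ whose images contain a given segment of length at least $c\lambda^{-n}$.
\item[(3)] If $J$ has scale $n$, there is a uniform bound on the number of top edges $a$ in level $n$ such that $\theta(a)$ overlaps $J$ and $a$ descends from an edge whose image contains $J$.
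\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ and $P'$ be the tightened flows of $e$ and $e'$ in a high level $k$. Choose $u,v\in P$ and $u',v'\in P'$ over the two ends of $\theta(e)\cap\theta(e')$. A point of $[u,v]$ lies on $[u,u']$, $[u',v']$, or $[v',v]$. In the first and last cases, (T4) puts its image within $C_0\lambda^{-k}$ of an end. So every top edge of $[u,v]$ whose image keeps further than that from the ends lies in $P'$. This proves (1). In the situation of (2) we can bound $k-n$ in terms of $c$, so any two of the edges are near each other.

In (3), $J$ is covered by $a$ alone or by two consecutive descendants, one of which is $a$. One of these contains one of the halves of $J$, so (2) leaves boundedly many possibilities for it. The image of the other starts at an endpoint of the first and runs along $J$. As $F$ acts freely on directions, boundedly many top edges of a level start in a given direction.
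\end{proof}

\section{Intersections with mapping tori}\label{induction}

\begin{lemma}\label{fg}
If $P$ is a mapping torus in $G$ and $H\le G$ is finitely generated, then every $H\cap gPg^{-1}$ is finitely generated. It is non-cyclic for only finitely many double cosets $HgP$.
\end{lemma}

\begin{proof}
The groups in question are the stabilizers $H_y$ of points $y\in G/P$. The group $F$ has finitely many orbits on $G/P$, with finitely generated stabilizers. So for finitely generated $U\le F$, the groups $U_y$ are finitely generated and are non-trivial for only finitely many $U$-orbits. Moreover, by \cite{Neumann}, there is a constant $C$ with
\[ \delta(U):=\sum_{y\in U\backslash G/P}\max\{\rk U_y-1,\,0\}\ \le\ C\rk U. \]
This settles the case $H\le F$.

Otherwise, by \cite{FH}, $H$ is an HNN extension of a finitely generated $U_1\le K:=H\cap F$ over a finitely generated subgroup $U_0$, with stable letter $t$, say. Put $U_j=\langle t^kU_1t^{-k}:0\le k<j\rangle$. For $j>i\ge1$, the group $U_j$ is an amalgam of $j-i+1$ conjugates of $U_i$ along $j-i$ conjugates of $U_{i-1}$.

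Suppose $(U_j)_y$ is non-cyclic. In the Bass--Serre tree of this amalgam, call a vertex or edge \emph{occupied} if its stabilizer in $(U_j)_y$ is non-trivial. Take a cocompact invariant subtree containing all occupied vertices. Suppose the occupied part of its quotient has $c$ components, and that collapsing each of them leaves a graph with first Betti number $b$. Additivity of Euler characteristic gives
\[ \rk (U_j)_y-1=\sum_v(\rk G_v-1)-\sum_e(\rk G_e-1)+(b+c-1), \]
where $G_v$ and $G_e$ run over the occupied vertex and edge groups. The last term is non-negative. If it vanishes, then $c=1$ and $b=0$, so the occupied part of the tree is non-empty and connected. Summing over $y$ gives
\[ \delta(U_j)\ \ge\ (j-i+1)\,\delta(U_i)-(j-i)\,\delta(U_{i-1}). \]
Taking $j=i+1$ shows that the integer sequence $\delta(U_j)$ is convex. It grows at most linearly, so it is eventually affine. Fix $i$ so large that equality holds for all $j$.

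Now let $H$ act on the Bass--Serre tree of its HNN splitting with vertex group $U_i$. Suppose $K_y$ is non-cyclic. Since $K$ is exhausted by the groups $t^{-j}U_{2j+1}t^{j}$, the vertices and edges with non-trivial stabilizer in $H_y$ form a non-empty connected subtree. The pairs consisting of a point $y$ and such a vertex or edge fall into finitely many $H$-orbits, with finitely generated stabilizers. So there are finitely many orbits of such $y$, and each $H_y$ is finitely generated. Finally, if $K_y$ is cyclic then so is $H_y$, because $G$ is torsion-free and hyperbolic.
\end{proof}

We prove (c)$\Rightarrow$(a) by induction on $m$, the case $m=0$ being trivial. \emph{From now on, $H$ is finitely generated and has no semi-fibre.} For $x\in\cX$, the group $H_x=H\cap G_x$ is finitely generated by Lemma~\ref{fg}, and it has no semi-fibre. So by induction it is quasiconvex in $G_x$, and hence in $G$.

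Fix a vertex $o\in X$. The \emph{depth} of a point is its distance from $Ho$. Fix a finite connected subgraph $C\subseteq H\backslash X$ which carries the fundamental group and contains a top edge. The top edges of its connected preimage $\wt C$ are the \emph{core edges}. The \emph{shadow} of $H$ is the subtree
\[ T_H=\theta(\wt C). \]

\begin{lemma}\label{coset}
For each $R$ there is an $R'$ such that, for all $x\in\cX$, a geodesic whose endpoints are within $R$ of both $Ho$ and $N_x$ has depth at most $R'$.
\end{lemma}

\begin{proof}
Translate by $H$ so that one endpoint is within $R$ of $o$. Only finitely many $x$ then arise. For each, the points within $R$ of both $Ho$ and $N_x$ lie in a bounded neighbourhood of the quasiconvex set $H_xo$.
\end{proof}

\begin{prop}\label{simplicial}
If $\lambda=1$, then $H$ is quasiconvex.
\end{prop}

\begin{proof}
For an edge $J$ of $T$, the preimage $L_J$ of its midpoint separates $X$. It is a uniform quasi-line, since the cyclic group $G_J$ acts cocompactly on it. Two such lines either are \emph{parallel}, meaning uniformly close, or have uniformly bounded projections to each other. In the second case, any geodesic from one to the other passes near both projections.

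Let $\gamma$ be a geodesic from $o$ to $ho$, and let $J_1,\dots,J_k$ be the edges from $\theta o$ to $h\theta o$. We may assume $o\in\wt C$. Then $\gamma$ and $\wt C$ both meet each $L_{J_i}$.

Suppose $L_{J_i}$ and $L_{J_{i+1}}$ are not parallel, and let $x$ be the common vertex of the two edges. A geodesic joining points of $\wt C$ on the two lines has bounded depth by Lemma~\ref{coset}. So the two projections have bounded depth. They are near $N_x$ and near $\gamma$.

List all these projections in order, preceded by $o$ and followed by $ho$. Consecutive terms are near a common $N_x$, as the lines between them are parallel. By Lemma~\ref{coset}, $\gamma$ has bounded depth.
\end{proof}

\emph{From now on, $\lambda>1$.}

\section{Sets with small boundary}\label{cuts}

The \emph{flow graph} $\cF$ has the top edges of $X$ as its vertices, with an arrow from each to each of its children. The group $G$ acts freely on $\cF$, and the quotient is the transition graph of the highest stratum.

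\begin{lemma}\label{flux}
For a finite set $S$ of vertices of $H\backslash\cF$, the number of arrows entering $S$ is at most a constant times the number leaving $S$.
\end{lemma}

\begin{proof}
The finite graph $G\backslash\cF$ is strongly connected. Summing directed cycles gives positive weights on its arrows such that equal weight enters and leaves each vertex. Lift these weights and sum over $S$.
\end{proof}

\begin{prop}\label{isop}
In an infinite component of $H\backslash\cF$, the finite sets with at most $N$ boundary arrows have bounded size, for each $N$.
\end{prop}

\begin{proof}
Write the component as $L\backslash\Omega$, where $\Omega$ is a component of $\cF$ with stabilizer $Q\le G$, and $L=H\cap Q$. The group $Q$ acts freely and cocompactly on $\Omega$. Identify $Q$ with an orbit. A set $S$ then gives a set $S'\subseteq L\backslash Q$ with $|\partial S'|\le C|\partial S|$ and $|S|\le C(|S'|+|\partial S|)$, where $C$ depends on a choice of finite generating set. So it suffices to prove the statement for the infinite Schreier graph $L\backslash Q$.

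\emph{Case 1: $Q\cap G_x$ is non-cyclic for some $x\in\cX$.}

Choose a quasiconvex free subgroup $\Phi\le Q\cap G_x$ of rank two, and let it act on $H\backslash G$ on the right. The stabilizer of $Hg$ is $\Phi\cap g^{-1}H_{gx}g$. If it is non-cyclic, then $gx$ lies in one of finitely many $H$-orbits, by Lemma~\ref{fg}.

Each $H_{gx}$ is quasiconvex. For two quasiconvex subgroups, only finitely many double cosets give infinite intersections of conjugates, and these intersections are finitely generated (see \cite{GMRS,Hruska}). So the sum $\rho$ of $\max\{\rk-1,0\}$ over the stabilizers of all $\Phi$-orbits is finite.

In the 4-regular Schreier graph of $\Phi$, a finite set $S'$ therefore spans at most $|S'|+\rho$ edges. So it has at least $2|S'|-2\rho$ boundary edges, which proves the claim.

\emph{Case 2: $Q\cap G_x$ is cyclic for every $x\in\cX$.}

We first show that $Q$ is a mapping torus with $Q\cap F\ne\{1\}$. Let $a$ and $b$ be consecutive descendants, in one level, of an edge in $\Omega$. Their images meet at some $x\in\cX$. Starting from $a$, repeatedly pass to the child adjacent to $x$. After boundedly many steps, two of these oriented edges lie in one $G$-orbit. This gives $g\in Q\cap G_x$ with $\pi(g)>0$ that moves $a$ a bounded distance. Similarly $b$ gives $g'$.

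As $\langle g,g'\rangle$ is cyclic, $a$ and $b$ are near the same axis. So $b$ is near some $g^ia$, and comparing levels bounds $|i|$. Thus $a$ is near $b$.

Let $\Omega_n$ be the graph on the members of $\Omega$ in level $n$ in which all such pairs $a,b$ are joined. By what we just proved, the $F$-stabilizer of each component of $\Omega_n$ has bounded rank. The children of the members of a component lie in a single component of $\Omega_{n+1}$.

Fix $e\in\Omega$, and let $A_n\le F$ be the stabilizer of the component containing its descendants in level $n$. Then $A_n\le A_{n+1}$. Any two members of $\Omega$ eventually have descendants in the same component, so $\bigcup A_n=Q\cap F$. Ascending chains of bounded rank in a free group stabilize \cite{Takahasi}, so $Q\cap F$ is finitely generated. It is non-trivial because $e$ has unboundedly many descendants in a level.

So $Q$ is finitely presented and one-ended, and $L$ is finitely generated by Lemma~\ref{fg}. Let $Y$ be a Cayley complex of $Q$ with triangular cells. Let $D\subseteq L\backslash Y$ be a finite connected subcomplex carrying the fundamental group.

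Suppose that $S_k\subseteq L\backslash Q$ are finite sets with bounded boundary and $|S_k|\to\infty$. Passing to largest components, we may assume they are connected. The boundary edges of $S_k$ are dual to disjoint tracks of bounded size.

A lift to $Y$ of a track that misses $D$ has two sides \cite{Dunwoody}. Call the side $V$ that misses the preimage of $D$ \emph{outer}. The $L$-translates of $V$ are equal or disjoint: their tracks are equal or disjoint, and all are at the same distance from that preimage. So if $J$ is the stabilizer of $V$ in $L$, then $J\backslash V$ embeds in $L\backslash Y$ as the outer side of the track. The group $J$ is the image of the fundamental group of the track, and is finitely generated. Since our tracks have bounded size, the pairs $(V,J)$ fall into finitely many \emph{types} under the action of $Q$.

If the $S_k$ move away from $D$, then each lies on the outer side of one of its own tracks. Pass to a subsequence on which these have the same type, and transport each $S_k$ into the outer side of the first of them. So in every case we may assume that all $S_k$ contain a common vertex.

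After passing to a further subsequence, there is an embedded ray each of whose initial segments lies in $S_k$ for all large $k$. The ray eventually leaves $S_k$ for good, so it crosses some track $\tau_k$ of $S_k$ an odd number of times. These tracks tend to infinity. So for large $k$ the tail of the ray is on the outer side of $\tau_k$.

Pass to a subsequence of constant type. For $k$ much larger than $j$, the outer side of $\tau_k$ is connected, misses $\tau_j$, and meets the outer side of $\tau_j$. So it is properly contained in that side. Lifting, we obtain $(V,J)$ and $s\in Q$ such that $sV\subsetneq V$ and $sJs^{-1}$ is the stabilizer of $sV$ in $L$.

As the $L$-translates of $V$ are equal or disjoint, $sJs^{-1}\le J$, and no positive power of $s$ lies in $L$, or therefore in $H$. The outer side $V$ is infinite. So is the other side, because the $\tau_k$ tend to infinity and have constant type. As $Q$ is one-ended, the lifted track is not compact, so $J$ is infinite. Thus $J$ is a semi-fibre of $H$, a contradiction.
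\end{proof}

\section{The shadow of a subgroup}\label{shadows}

A \emph{node} is a branch point of $T_H$ or an endpoint of the image of a core edge. Nodes lie in $\cX$. A \emph{face} is a maximal open segment of $T_H$ containing no node.

Distinct faces are disjoint. A face that overlaps $\theta(c)$, for a core edge $c$, is contained in $\theta(c)$, and every face overlaps some $\theta(c)$. An element of $H$ preserving a face preserves its length, so lies in $F$, and so is trivial by (T1).

\begin{lemma}\label{node}
If a node $y$ is interior to a segment $I\subseteq T_H$, then for some core edge $c$ the intersection $\theta(c)\cap I$ is a nondegenerate segment ending at $y$.
\end{lemma}

\begin{proof}
Otherwise every $\theta(c)$ containing one of the two directions of $I$ at $y$ contains both. As $y$ is a node, $T_H$ then has a third direction at $y$. Take an edge path in $\wt C$ from a vertex lying over that direction to one lying over a direction of $I$. Consider its first edge whose image enters a direction of $I$. That image contains one such direction and not the other, a contradiction.
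\end{proof}

We approximate faces using finite complexes. Let $e$ be a top edge with $\theta(e)\subseteq T_H$. By Lemma~\ref{overlap}(1), it shares a descendant with a core edge.

Attaching to a horizontal edge a new copy of the cell above it does not change the homotopy type of a complex. Do this repeatedly to $C$, and separately to a copy of $e$, until the shared descendant appears in both, and glue along it. Next perform $k$ rounds, each of which attaches a cell above every horizontal edge that lacks one. Finally, fold: identify adjacent edges that have the same image in $H\backslash X$, and identify cells above the same edge.

The result is a finite connected complex $Z$ mapping to $H\backslash X$. Its fundamental group is a quotient of $\pi_1C$ and surjects onto $H$. Each edge has at most one cell above it. Let $\wt Z\to X$ be the corresponding $H$-cover. Levels, children and $\theta$ make sense in $\wt Z$.

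The \emph{roots} in $\wt Z$ are the core edges and the translates of $e$. Every top edge of $\wt Z$ descends from a root. A top edge is a \emph{frontier edge} if it has no cell above it.

\begin{lemma}\label{tiles}
There is an $N$, independent of $e$ and $k$, such that the frontier edges of $\wt Z$ are partitioned equivariantly into finite sets, called \emph{tiles}, with the following properties.
\begin{enumerate}
\item[(1)] There are at most $N$ orbits of tiles.
\item[(2)] If one edge of a tile descends from a root $c$, then all do, and their images concatenate to a subsegment of $\theta(c)$.
\item[(3)] Suppose $y$ is a node interior to $\theta(c)$, for a root $c$, and $\delta>0$. If $k$ is large, then no tile descending from $c$ has image containing the $\delta$-neighbourhood of $y$ in $\theta(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Remove from $Z$ the open top edges and the open cells above them, and let $W$ be a component of what remains. Then $\theta$ is constant on each lift of $W$. We claim that $W$ is contractible or $\chi(W)\le0$.

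If $\pi$ vanishes on $\pi_1W$, then levels are defined on $W$. Collapsing cells through their bottoms, lowest first, reduces $W$ to a graph, and the claim follows. Otherwise consider the chain complex of the infinite cyclic cover over $\mathbb Q[t^{\pm1}]$. Here $H_0$ is torsion. Also $H_2=0$, since a lowest cell in a 2-cycle would have an uncancelled bottom edge. So $\chi(W)\le0$.

Let $r=\rk\pi_1C$, let $E$ count the frontier edges of $Z$, and let $V$ count the contractible components $W$. Then
\[ 1-r\ \le\ \chi(Z)\ =\ \sum_W\chi(W)-E\ \le\ V-E. \]

Suppose $W$ is contractible and contains no endpoint of a root. A lift $\wt W$ is finite. Take a top edge with an end in $\wt W$, descending from a root $c$. Tracing its ancestry back towards $c$, we find two consecutive descendants of $c$ with ends in $\wt W$. From each of them, repeatedly pass to the child at that end. This raises the level, so it stops at a frontier edge. We obtain two frontier ends in $\wt W$, both descending from $c$ and pointing in different directions in $T$.

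Call such a $W$ \emph{plain} if it contains exactly two frontier ends. Define tiles by chaining frontier edges through the lifts of plain components. The previous paragraph shows that all edges of a chain descend from $c$ if one does, and that their images run monotonically along $\theta(c)$. An infinite chain would be invariant under an infinite cyclic subgroup of $H$, so it would have infinite length, which is impossible. This proves (2).

Let $p$ count the plain components, and let $r_0$ be one more than the number of top edges of $C$. At most $2r_0$ components contain an endpoint of a root. Every other contractible component that is not plain has at least three frontier ends, so there are at most $\frac23(E-p)$ of them. Hence $E-p\le r+2r_0+\frac23(E-p)$. There are $E-p$ orbits of tiles, so (1) holds with $N=3(r+2r_0)$.

For (3), Lemma~\ref{node} gives a core edge $c'$ such that $\theta(c)\cap\theta(c')$ is nondegenerate and ends at $y$. By Lemma~\ref{overlap}(1), $c$ and $c'$ have a common descendant in $X$ whose image lies within $\delta$ of $y$.

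Join $c$ to $c'$ by a path in the cover of the complex built before the $k$ rounds. For large $k$, this path flows to a horizontal path in a single level. So corresponding descendants of the two copies of the common descendant are joined by a path that maps to a loop in a tree. Folding identifies them. Thus $c$ and $c'$ have a common descendant $b$ in $\wt Z$ with $\theta(b)$ within $\delta$ of $y$.

A tile descending from $c$ whose image contains $\theta(b)$ includes a descendant of $b$, since frontier edges have no children in $\wt Z$. By (2), its image then lies in $\theta(c')$, so it does not extend past $y$.
\end{proof}

\begin{prop}\label{finite}
There are finitely many $H$-orbits of faces.
\end{prop}

\begin{proof}
Let $I_1,\dots,I_q$ be faces in distinct orbits, with $I_j\subseteq\theta(c_j)$ for core edges $c_j$. Form $Z$ with $e$ a core edge.

Some tile $J_j$ descending from $c_j$ has image meeting the middle third of $I_j$. For otherwise $\wt Z$ would contain an infinite chain of descendants lying over $I_j$. Two of them would be in one orbit, giving $h\in H$ with $\pi(h)>0$ and $hI_j\cap I_j\ne\emptyset$. This is impossible.

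Each end of $I_j$ is an end of $\theta(c_j)$, a node, or a limit of nodes in $\theta(c_j)$. So by Lemma~\ref{tiles}(3), for large $k$ the image of $J_j$ lies within $|I_j|/10$ of $I_j$.

Suppose $J_i=hJ_j$ with $i\ne j$. The faces $I_i$ and $hI_j$ are disjoint and contain no branch points of $T_H$. So $|hI_j|/3\le|I_i|/10$ and $|I_i|/3\le|hI_j|/10$, which is absurd. Hence $q\le N$.
\end{proof}

The next result says that, far from $H$, the shadow is filled out by very long faces.

\begin{prop}\label{long}
For each $c>0$ there is a $c'>0$ such that for each $C$ there is a $D$ with the following property. Let $e$ be a top edge in level $n$ of depth at least $D$, and let $\sigma\subseteq\theta(e)\cap T_H$ be a segment of length at least $c\lambda^{-n}$. Then $\sigma$ meets a face longer than $C\lambda^{-n}$ in a segment of length at least $c'\lambda^{-n}$.
\end{prop}

\begin{proof}
Replacing $e$ by a descendant boundedly many generations later, we may assume $\sigma=\theta(e)$. Then $e$ lies in one of the finitely many components of $H\backslash\cF$ that contain core edges. Taking $D$ large, we may assume that this component is infinite.

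Fix an integer $j$, and put $\varepsilon=c_0\lambda^{-j}/3$. Suppose that every open subsegment of $\theta(e)$ of length $\varepsilon\lambda^{-n}$ contains a node. By Lemma~\ref{tiles}(2) and (3), we can form $Z$ so that all tiles descending from $e$ have images of length at most $c_0\lambda^{-n-j}$.

Call a top edge $a$ of $\wt Z$ in level $i$ \emph{active} if every tile containing a descendant of $a$ has image of length at most $c_0\lambda^{-i}$. Frontier edges are not active, by the choice of $c_0$. Let $S$ be the finite set of images of active edges in $H\backslash\cF$.

Suppose $a$ is active and one of its children is not. Then $a$ has a descendant in a tile whose image $J$ has scale $i$. By Lemma~\ref{tiles}(2), $a$ descends from a root whose image contains $J$. By Lemmas~\ref{overlap}(3) and \ref{tiles}(1), there are boundedly many possibilities for the image of $a$ in $H\backslash\cF$. So boundedly many arrows leave $S$. By Lemma~\ref{flux}, $|\partial S|$ is bounded independently of $e$ and $j$.

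On the other hand, the descendants of $e$ in the first $j$ generations are all active. Each generation contributes a new vertex of $H\backslash\cF$. Otherwise we would have a finite set that no arrow leaves, which by Lemma~\ref{flux} would be a whole component. So $S$ has at least $j$ members in the component of $e$. For a sufficiently large $j$, independent of $e$, this contradicts Proposition~\ref{isop}.

So $\theta(e)$ meets a face $I$ in a segment of length at least $\varepsilon\lambda^{-n}$. By Proposition~\ref{finite} and Lemma~\ref{overlap}(2), only finitely many $H$-orbits of edges do this with $|I|\le C\lambda^{-n}$. Choose $D$ to exclude them.
\end{proof}

\begin{lemma}\label{ends}
The endpoints of faces lie in $\cX$.
\end{lemma}

\begin{proof}
Suppose $x\notin\cX$ is an endpoint of a face $I\subseteq\theta(c)$, where $c$ is a core edge. Then $x$ is interior to $\theta(c)$ and is not a node. So nodes accumulate at $x$ along $\theta(c)$ on the side away from $I$, which we call the far side. Let $e_k$ be the descendant of $c$ in level $k$ whose image contains $x$.

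The depth of $e_k$ tends to infinity. Indeed, for large $k$ one endpoint of $\theta(e_k)$ lies in $I$. If $e_k$ is within a fixed distance of $ho$, then $h^{-1}I$ contains one of finitely many points, so it is one of finitely many faces. But its length is comparable to $\lambda^k|I|$, so $k$ is bounded.

Let $u_k\lambda^{-k}$ be the length of the far part of $\theta(e_k)$. If $u_k<c_0/\lambda$, then $x$ lies in the image of the last child, and $u_{k+1}=\lambda u_k$. So $u_k\ge c_0/\lambda$ for infinitely many $k$. Along these $k$, Proposition~\ref{long} gives faces $I_k\subseteq\theta(c)$ that overlap the far part of $\theta(e_k)$ and satisfy $\lambda^k|I_k|\to\infty$. Since nodes accumulate at $x$, also $|I_k|\to0$.

So the scale $n_k$ of $I_k$ tends to infinity, and $n_k<k$ for large $k$. Thus $\theta(e_{n_k})$ overlaps $I_k$. By Lemma~\ref{overlap}(3) and Proposition~\ref{finite}, the edges $e_{n_k}$ lie in finitely many $H$-orbits. This contradicts their depth tending to infinity.
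\end{proof}

\section{Quasiconvexity}\label{geodesics}

We now convert our knowledge of the shadow into control of geodesics.

\begin{lemma}\label{step}
For each $R$ there are $D$ and $R'$ with the following property. Suppose $v,v'\in\cV$ are within $R$ of each other, $v$ has depth at least $D$, and $\theta v,\theta v'$ are distinct points of $T_H$. Then some face $I$ contains $\theta v$ or $\theta v'$. Moreover, either $I$ contains both, or $v$ is within $R'$ of $N_x$ for an endpoint $x$ of $I$.
\end{lemma}

\begin{proof}
Let $v$ be in level $n$. There are finitely many $G$-orbits of such pairs. So $[\theta v,\theta v']$ has length at most $C\lambda^{-n}$, for a constant $C$, and contains $\theta(b)$ for a top edge $b$ near $v$.

For large $D$, Proposition~\ref{long} gives a face $I$ longer than $C\lambda^{-n}$ that meets $\theta(b)$ in a segment $\sigma$ of length comparable to $\lambda^{-n}$. As $I$ contains no branch point of $T_H$, it contains $\theta v$ or $\theta v'$. If it does not contain both, then an endpoint $x$ of $I$ is within $C\lambda^{-n}$ of $\sigma$.

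By Proposition~\ref{finite}, we may translate so that $(I,x)$ is one of finitely many pairs. By Lemma~\ref{ends}, some $g\in G_x$ with $\pi(g)>0$ contracts an initial segment $I_0$ of $I$ at $x$ into itself. Take the largest $i$ with $\sigma\subseteq g^iI_0$, or $i=0$ if $\sigma\not\subseteq I_0$.

Then $g^{-i}b$ lies in a bounded range of levels, and its image meets $I$ in a segment whose length is bounded below. By Lemma~\ref{overlap}(2), there are finitely many possibilities for $g^{-i}b$. As $g$ preserves $N_x$, the edge $b$ is near $N_x$.
\end{proof}

\begin{lemma}\label{persist}
Let $w\in H\cap F$ be non-trivial, and let $\gamma$ be a geodesic joining its fixed points in $\partial X$. Every point of $\gamma$ is near a vertex $v$ with $\theta v\in T_H$, uniformly in $w$.
\end{lemma}

\begin{proof}
Let $\ell_n$ be the axis of $w$ in $X_n$. Let $A\subseteq T_H$ be its axis, or its unique fixed point, in $T$. Applying (T4) to $[w^{-1}z,wz]$ for $z\in\ell_n$ shows that $\theta(\ell_n)$ is within $C_0\lambda^{-n}$ of $A$. By Lemma~\ref{ladder}, each point of $\gamma$ is near a vertex $z$ of some $\ell_n$.

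Let $a,b\in\ell_n$ be at distance $R$ from $z$ on either side. For $k\ge0$, let $a_k$ and $b_k$ be the points of $\ell_{n+k}$ closest to $f^k(a)$ and $f^k(b)$. Extend these to sections in $\bigcup\ell_i$ for $k<0$.

The outward rays of $\ell_{n+k}$ starting at $a_k$ together form a quasiconvex set, by Lemma~\ref{ladder}, and this set accumulates at one end of $\gamma$. The same holds for the $b_k$ and the other end. Since levels are uniformly properly embedded, the distances from $z$ to these two sets tend to infinity with $R$, uniformly.

Fix $R$ large. Thin quadrilaterals show that $z$ is near a geodesic of $X$ from $a$ to $b$, and then that it is near one from $a_k$ to $b_k$, for every $k\ge0$. These two points are $k$ levels above $z$. So their distance tends to infinity with $k$, uniformly.

The segment $[a_k,b_k]\subseteq\ell_{n+k}$ lies in $[f^k(a),f^k(b)]$. So it is covered by the tightened flows of the $2R$ edges of $[a,b]$. Thus, given $M$, for some bounded $k$ we can find vertices $v^-,v,v^+$ in this order on $\ell_{n+k}$, at least $M$ apart, and all on the tightened flow of a single edge of $[a,b]$. By (T3), $\theta$ is monotone on $[v^-,v^+]$; it is constant there if that edge is lower.

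We claim that, for a suitable constant $M$, the line $\ell_{n+k+j}$ meets $[f^j(v^-),f^j(v)]$ for all $j\ge0$. Otherwise the two endpoints have the same projection to that line. Follow the flow lines from the single edge up to $v^-$ and $v$, and continue along the projections of their flows to $\bigcup\ell_i$. This gives two sections that start at distance at most 1 and end at the same point. They are uniform quasigeodesics, so they are uniformly close in each level. For large $M$, this fails in level $n+k$.

The image of $[f^j(v^-),f^j(v)]$ lies in $[\theta v^-,\theta v]$. Letting $j\to\infty$, we see that $A$ meets $[\theta v^-,\theta v]$. Likewise it meets $[\theta v,\theta v^+]$. As $A$ is convex, $\theta v\in A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first complete the induction. The case $\lambda=1$ is Proposition~\ref{simplicial}, so suppose $\lambda>1$. We may assume that $H$ is not cyclic. Then $H\cap F$ is an infinite normal subgroup of $H$, so the fixed pairs of its elements are dense in the pairs of limit points of $H$. Hence, for each $h\in H$, some geodesic as in Lemma~\ref{persist} passes near both $o$ and $ho$. It suffices to bound the depth of its subsegment $\gamma$ between these two places.

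Lemma~\ref{persist} gives vertices $v_0,\dots,v_l$ near points at unit spacing along $\gamma$, with $\theta v_i\in T_H$. For a face $I$ with endpoints $x$ and $x'$, put $W_I=N_x\cup N_{x'}$. These sets are uniformly quasiconvex, because $N_x$ is near $N_{x'}$ by Proposition~\ref{finite}.

Consider a maximal run of consecutive indices for which $\theta v_i$ lies in one face $I$. We claim that the vertex $v$ at either end of the run is near $W_I$. Vertices of bounded depth form finitely many $H$-orbits, and $v$ determines $I$. So the claim holds if $v$ has bounded depth, and in particular if $v$ is $v_0$ or $v_l$.

Otherwise, apply Lemma~\ref{step} to $v$ and its neighbour $v'$ outside the run. If the resulting face is $I$, the claim follows. If not, then $v$ is near some $v''\in\cV$ for which $\theta v''$ is an endpoint of a face, and so lies in no face. Apply Lemma~\ref{step} to $v$ and $v''$. This time the face must be $I$, and the claim follows.

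By quasiconvexity, the whole run is near $W_I$. So \emph{every point of $\gamma$ is near $N_x$ for some $x\in\cX\cap T_H$ that lies in no face.}

Choose such an $x$ for each of our unit-spaced points. By Lemma~\ref{step}, there is a constant $D$ such that consecutive choices agree wherever the depth exceeds $D$. We may take $D$ larger than the depths of the ends of $\gamma$. Each maximal subsegment of depth greater than $D$ is then near a single $N_x$, and its endpoints have depth $D$. By Lemma~\ref{coset}, it has bounded depth. So $H$ is quasiconvex.

It remains to treat a general $G$ as in the theorem. A semi-fibre of $H\cap G'$ in a subgroup $G'\le G$ is a semi-fibre of $H$. So we may pass to a subgroup of finite index and assume $G=\mathbb F\rtimes\Z$, with $\mathbb F$ free. We may also assume that $G$ is not free.

By \cite[Theorem 1.1]{Linton}, $G$ is hyperbolic relative to finitely many subgroups $P$, each isomorphic to a mapping torus of a finitely generated free group, and $H$ is relatively quasiconvex. Each $P$ is quasiconvex and has $\chi(P)=0$.

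The group $P\cap\mathbb F$ is finitely generated. This is clear if $P$ is cyclic. Otherwise, by \cite{FH}, $P$ is an HNN extension of a finitely generated subgroup of $\mathbb F$ over a free factor. As $\chi(P)=0$, the extension is ascending. So $P\cap\mathbb F$ is an ascending union of subgroups of bounded rank, and this union stabilizes \cite{Takahasi}.

The groups $H\cap gPg^{-1}$ are finitely generated, by \cite[Theorem 9.1]{Hruska} and \cite[Proposition 2.29]{Osin}, and they have no semi-fibres. So they are quasiconvex by the case already proved. A finitely generated relatively quasiconvex subgroup whose peripheral intersections are undistorted is itself undistorted \cite[Theorem 1.4]{Hruska}. So $H$ is quasiconvex in $G$.
\end{proof}

\end{document}
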